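\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Uq}{U_q(\mathfrak{g})}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[The quantum orbit method for ergodic actions]
{The quantum orbit method for ergodic actions of subexponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
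\begin{abstract}
The Poisson homogeneous spaces of a compact semisimple Lie group $U$ are
described, up to coverings, by real forms of Levi subalgebras and torus
data. In this paper a counterpart is proved for ergodic actions of the
$q$-deformation of $U$, for every $U$ and every $0<q<1$. The multiplicities
of such an action grow subexponentially if and only if it has a tracial
state. This happens if and only if it has finite index in the algebra of
locally finite operators on a finite sum of unitary highest weight modules
over a twisted quantized enveloping algebra. Its von Neumann algebra is then
a finite sum of amplified noncommutative tori. No embedding in the quantized
function algebra and no classical limit is assumed.
\end{abstract}
\maketitle

\section{Introduction}

Quantum versions of the orbit method relate the representations of a
quantized homogeneous space to the underlying Poisson geometry. Let $U$ be a
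compact, connected, simply connected semisimple Lie group with its
Bruhat-Poisson structure. Irreducible $*$-representations were matched with
symplectic leaves by Soibel'man \cite{S} for $U$ itself, by Stokman and
Dijkhuizen \cite{SD} and Stokman \cite{St} for flag manifolds, and by
Neshveyev and Tuset \cite{NT} for all quotients by closed Poisson-Lie
subgroups. In these results the quantum space is given in advance. Here we
ask which quantum homogeneous spaces exist, and whether they are governed by
the same data as the Poisson homogeneous spaces.

The Poisson side is understood through the work of Drinfel'd \cite{Dr} and
Karolinsky \cite{Kar}. The quantum homogeneous spaces are the ergodic
actions of the quantum group. Some of them have no classical counterpart,
since their multiplicities grow exponentially \cite{BDV}, whereas for a
compact group a multiplicity never exceeds the dimension of the
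representation \cite{HLS}. A growth condition is therefore necessary.
Classifications are known for $U=\mathrm{SU}(2)$ (Tomatsu \cite{T1}, De Commer
and Yamashita \cite{DY2}, following Wassermann \cite{W}). In higher rank they
are known when the branching rules are prescribed to be those of $U$
(Neshveyev and Yamashita \cite{NY}) or those of the full flag manifold of
$\mathrm{SU}(n)$ (Hoshino \cite{H}).

In this paper we assume only subexponential growth. From an arbitrary
ergodic action with this property we extract a set of simple roots, a diagram
involution of this set, one parameter for each of its orbits, and a
noncommutative torus. These data define a twisted form of $\Uq$. We prove that
the action is recovered, up to finite index, from finitely many unitary
highest weight modules of the twisted algebra (Theorem \ref{main}). The theorem
applies to every quantum homogeneous space with classical multiplicities, and
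to every one whose $C^*$-algebra is of type I. In the last section we
determine the associated von Neumann algebras.

\section{Quantum homogeneous spaces and highest weight modules}
In this section we introduce the two classes of objects to be compared and
state the main theorem.

\subsection{Quantum groups.}
Let $\mathfrak{g}$ be the complexified Lie algebra of $U$. We identify its set
of simple roots $\Sigma=\{\alpha_1,\ldots,\alpha_r\}$ with $\{1,\ldots,r\}$.
The symbols $W$, $P$, $P^+$, $Q^+$, $\rho$ and $(\cdot,\cdot)$ denote the Weyl
group, the weight lattice, the dominant weights, the positive cone of the root
lattice, the half sum of the positive roots and an invariant inner product.
Kostant's partition function is written $\mathfrak{p}(\beta)$.

Fix $0<q<1$ and put $q_i=q^{(\alpha_i,\alpha_i)/2}$ and
$c_i=(q_i^{-1}-q_i)^{-1}>0$. The Hopf-$*$-algebra $\Uq$ is generated by
commuting invertible self-adjoint elements $K_i$ and by elements $E_i$. The
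relations are $K_iE_jK_i^{-1}=q^{(\alpha_i,\alpha_j)}E_j$, the quantum Serre
relations for the $E_i$, and
\begin{equation}\label{rel}
E_iE_j^*-q^{-(\alpha_i,\alpha_j)}E_j^*E_i=\delta_{ij}c_i(1-K_i^2).
\end{equation}
The $K_i$ are group-like and $\Delta(E_i)=E_i\otimes 1+K_i\otimes E_i$. With
$F_i=E_i^*K_i^{-1}$ these are the conventions of \cite{J} and \cite{L}. The
antipode $\mathsf{S}$ satisfies $\mathsf{S}^2=\mathrm{Ad}\,K_{2\rho}^{-1}$.
Let $U^+$ and $U^-$ be the subalgebras generated by the $E_i$ and by the
$E_i^*$. We write $U^\pm_\beta$ for their components of weight $\pm\beta$,
which have dimension $\mathfrak{p}(\beta)$.

Finite dimensional modules are always $P$-weighted $*$-representations. The
irreducible one of highest weight $\lambda\in P^+$ is $V(\lambda)$. It has
character $\chi_\lambda$ and a unit highest weight vector $v_\lambda$.

\subsection{Quantum homogeneous spaces.}
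A module $*$-algebra is a unital $*$-algebra $A$ which is a left $\Uq$-module
algebra with $(x\cdot a)^*=\mathsf{S}(x)^*\cdot a^*$.

\begin{Def}
A quantum homogeneous space is a module $*$-algebra $A$ such that $A$ is a sum
of modules $V(\lambda)$, its invariants are the scalars, and the invariant
functional $h$ with $h(1)=1$ satisfies $h(a^*a)>0$ for $a\neq0$. The
multiplicity of $V(\lambda)$ in $A$ is denoted by $m_A(\lambda)$.
\end{Def}

These are the algebras of finite vectors in the ergodic $C^*$-algebraic
coactions of $\C_q[U]$. We use the following facts, see \cite{B},
\cite[sect. 2]{BDV} and \cite[sect. 3]{T1}. The multiplicities are finite.
Left multiplication is bounded on the completion $L^2(A)$ for the inner product
$\langle a,b\rangle=h(a^*b)$, and $h$ extends to a faithful normal state on the
weak closure $\cN$ of $A$. We have
$\langle a,x\cdot b\rangle=\langle x^*\cdot a,b\rangle$. Finally,
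$h(ab)=h(b\sigma(a))$ for an algebra automorphism $\sigma$ of $A$ which is
diagonalizable with positive eigenvalues.

\subsection{Twisted highest weight modules.}
\begin{Def}
A twisting datum consists of
\begin{enumerate}
\item[{\bf --}] a subgroup $L\subseteq P$ and an $L$-graded $*$-algebra
$D=\bigoplus_{\mu\in L}D_\mu$ in which each $D_\mu$ is spanned by a unitary;
\item[{\bf --}] a subset $S\subseteq\Sigma$ and an involution $\tau$ of $S$ with
$\alpha_i-\alpha_{\tau i}\in L$ and $\alpha_i+\alpha_{\tau i}\perp L$ for
$i\in S$;
\item[{\bf --}] nonzero central elements
$d_i\in D_{\alpha_i-\alpha_{\tau i}}$ \textup{(}$i\in S$\textup{)} with
$d_i^*=d_{\tau i}$.
\end{enumerate}
For $i\notin S$ we put $\tau i=i$ and $d_i=0$.
\end{Def}

The orthogonal involution with $(-1)$-eigenspace $\R L$ maps $\alpha_i$ to
$\alpha_{\tau i}$ for $i\in S$. Hence $\tau$ is a diagram automorphism of $S$.

Consider a $P$-graded right $D$-module $H$ with an inner product, such that the
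weight spaces are orthogonal and the homogeneous unitaries of $D$ act
unitarily. Let $K_\beta$ act on vectors of weight $\mu$ by $q^{(\beta,\mu)}$.
Let $\mathcal{E}(H)$ be the span of the $P$-homogeneous $D$-linear operators
having an adjoint on $H$. Given $e_i\in\mathcal{E}(H)$ of weight $\alpha_i$,
put
\begin{equation}\label{inner}
\begin{gathered}
K_i\cdot a=K_iaK_i^{-1},\\
E_i\cdot a=e_ia-(K_i\cdot a)e_i,\qquad
E_i^*\cdot a=e_i^*a-(K_i\cdot a)e_i^*
\end{gathered}
\end{equation}
for $a\in\mathcal{E}(H)$, and
\[
y_{ij}=\delta_{ij}-c_i^{-1}\bigl(e_ie_j^*-q^{-(\alpha_i,\alpha_j)}e_j^*e_i\bigr).
\]
By direct expansion, the relation \eqref{rel} holds when applied to $a$ if and
only if the first of the identities
\begin{equation}\label{defect}
y_{ij}\,a=(K_iK_j\cdot a)\,y_{ij},\qquad s(e)\,a=(K_\beta\cdot a)\,s(e)
\end{equation}
holds. A Serre polynomial $s$ of weight $\beta$ is skew-primitive already in
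the free algebra. Hence $s(E)\cdot a=0$ is equivalent to the second identity.

\begin{Def}
We call $H$ a unitary module for the twisting datum if the $e_i$ satisfy the
quantum Serre relations and
\begin{equation}\label{twrel}
e_ie_j^*-q^{-(\alpha_i,\alpha_j)}e_j^*e_i=c_i(\delta_{ij}-\delta_{j,\tau i}z_i),
\qquad z_i\xi:=K_iK_{\tau i}(\xi d_i).
\end{equation}
It is a highest weight module if it is generated by a nonzero weight vector
killed by all $e_i$. It has length $\ell$ if it is an orthogonal sum of $\ell$
highest weight modules.
\end{Def}

For a unitary module \eqref{defect} holds for all $a$, so \eqref{inner} turns
$\mathcal{E}(H)$ into a module $*$-algebra. We write $F(H)$ for its locally
finite part. If $V$ is a finite dimensional $\Uq$-module, then $V\otimes H$ is
a unitary module through the operators $E_i\otimes1+K_i\otimes e_i$. The
invariants in $V\otimes\mathcal{E}(H)$ are the module maps $H\to V\otimes H$
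that have an adjoint. Their components, for varying $V$, span $F(H)$.

\begin{lem}\label{models}
If $H$ has length $\ell$, then $V(\lambda)$ occurs in $F(H)$ at most
$\ell^2\dim V(\lambda)$ times. If $\ell=1$, then $F(H)$ is a quantum
homogeneous space.
\end{lem}
\begin{proof}
Let $H^{(0)}$ be the $D$-span of the $\ell$ generators, and let
$H^{(k+1)}=\sum_ie_i^*H^{(k)}$. By \eqref{twrel} the $e_i$ lower $k$ by one.
Hence $H$ is the orthogonal sum of the $H^{(k)}$, and $H^{(0)}$ is the joint
kernel of the $e_i$.

Let $\eta\in V\otimes H$ be killed by all $E_i\otimes1+K_i\otimes e_i$. Its
first nonzero component in $\bigoplus_kV\otimes H^{(k)}$ is killed by all
$K_i\otimes e_i$. So $\eta$ is determined by its component in
$V\otimes H^{(0)}$. The weight spaces of $V\otimes H^{(0)}$ have dimension at
most $\ell\dim V$, and a module map $H\to V\otimes H$ is determined by $\ell$
such weight vectors $\eta$. This proves the bound.

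For $\ell=1$ it follows that the invariants are the scalars. The coaction
$F(H)\to F(H)\otimes\C_q[U]$ is an injective $*$-homomorphism. Composing it with
the tensor product of any vector state and the Haar state gives $h$. The Haar
state is faithful, so $h(a^*a)>0$ for $a\neq0$.
\end{proof}

Our main result is a converse to this lemma.

\begin{thm}\label{main}
For a quantum homogeneous space $A$ the following are equivalent.

{\bf (a)} $m_A(\lambda)=O(e^{\epsilon|\lambda|})$ for every $\epsilon>0$.

{\bf (b)} $m_A(\lambda)\leq\dim V(\lambda)$ for all $\lambda\in P^+$.

{\bf (c)} $A$ has a tracial state.

{\bf (d)} There are a twisting datum, a unitary module $H$ of finite length and
an embedding $A\subseteq F(H)$ of module $*$-algebras, such that $F(H)$ is
finitely generated as a left and as a right $A$-module.
\end{thm}

\begin{rem}
{\bf (a)} A unital $C^*$-algebra of type I has a finite dimensional simple
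quotient. So condition {\bf (c)} holds whenever a $C^*$-completion of $A$ is of
type I, as is the case in \cite{S}, \cite{St} and \cite{NT}.

{\bf (b)} In \cite{Kar} a Lagrangian subalgebra of $\mathfrak{g}$ is described
by a parabolic subalgebra, a real form of the semisimple part of its Levi
factor, and a Lagrangian subspace of the center of the Levi factor. The
analogous ingredients here are $S$, the involution $\tau$ together with the
signs of the $d_i$ at its fixed points (a Vogan diagram), and $D$. This analogy
is not used in the proofs.

{\bf (c)} Relations of the form \eqref{twrel}, and their use for constructing
quantum homogeneous spaces, are due to De Commer \cite{DC} for
$\tau=\mathrm{id}$ and to De Commer and Matassa \cite{DMa} for diagram
involutions. What is new is that they arise from every action satisfying
{\bf (a)}.
\end{rem}

\begin{rem}\label{examples}
A highest weight module is determined by the datum and its highest weight. The
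highest weight can be made $0$ by rescaling the $d_i$. The module exists
precisely when the Hermitian form dictated by \eqref{twrel} is positive
semidefinite. This always holds for $S=\emptyset$, by section \ref{fock}.

In rank one with $L=0$ and highest weight $0$ we have
\[
\|e_1^{*n}\xi\|^2=c_1\bigl(1+q_1^{-2}+\cdots+q_1^{-2(n-1)}\bigr)
\bigl(1-d_1q_1^{-2(n-1)}\bigr)\|e_1^{*(n-1)}\xi\|^2
\]
for the generator $\xi$. So either $d_1\leq0$, which gives the Podle\'s spheres,
or $d_1\in q_1^{2\mathbb{Z}_+}$, which gives the matrix algebras. The quantum
real projective plane has index two in a Podle\'s sphere \cite{T1}, which
illustrates the finite index in {\bf (d)}. For type $A$ and $\tau=\mathrm{id}$
the positivity condition is studied in \cite{DMo}. We do not solve it in closed
form in general, and we do not list the subalgebras of finite index in a given
$F(H)$.
\end{rem}

The proof of {\bf (a)}$\Rightarrow${\bf (d)} has three steps. An integrality
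argument first produces minimal projections in a subalgebra of $\cN$, and
bounds the characters of the resulting representations of $A$. We then show
that the action of $\Uq$ is inner in these representations, which forces
\eqref{twrel}. Finally a Casimir operator converts the character bound into the
two finiteness statements.

\subsection{Towards a proof of Theorem \ref{main}.}\label{towards}
The implication {\bf (b)}$\Rightarrow${\bf (a)} is clear, and
{\bf (d)}$\Rightarrow${\bf (a)} follows from Lemma \ref{models}. For finite
dimensional modules $V,V'$ we let $\Uq$ act on $\Hom(V,V')\otimes A$ by
\begin{equation}\label{action}
x\cdot(t\otimes a)=\sum x_{(1)}\,t\,\mathsf{S}(x_{(3)})\otimes x_{(2)}\cdot a.
\end{equation}
This action is compatible with products and adjoints. Its invariants are the
$\Uq$-maps $V\to V'\otimes A$.

The implication {\bf (c)}$\Rightarrow${\bf (b)} is a standard argument,
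cf.\ \cite{T1}. The invariants in $V(\lambda)^*\otimes A$ form a Hilbert space
of dimension $m_A(\lambda)$ with inner product $T^*T'\in\C$. An orthonormal
basis gives mutually orthogonal projections $T_jT_j^*$. If $\theta$ is a
tracial state, then $(\Tr\otimes\theta)(T_jT_j^*)=1$ for each $j$, whence
{\bf (b)}.

It remains to derive {\bf (c)} and {\bf (d)} from {\bf (a)}, which we assume
until the end of section \ref{hw}.

The invariance of $h$ gives $\sigma(x\cdot a)=\mathsf{S}^2(x)\cdot\sigma(a)$,
so the automorphism $K_{2\rho}\sigma$ commutes with $\Uq$. Put
\[
\Pi=P\times\R,\qquad \hgt(\mu,t)=(2\rho,\mu)-t,
\]
and identify $P$ with $P\times\{0\}$. We call $\hgt$ the height. Let
$A_{(\mu,t)}$ consist of the elements of weight $\mu$ on which $K_{2\rho}\sigma$
acts by $q^t$. This is a $\Pi$-grading of the $*$-algebra $A$, for which $E_i$
has degree $\alpha_i$, and
\begin{equation}\label{KMS}
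h(ab)=q^{-\hgt(g)}h(ba),\qquad a\in A_g,\ b\in A.
\end{equation}

We use a graded version of the module category of \cite{DY1}. A graded module
is a finite dimensional module $V$ with an orthogonal decomposition in
submodules indexed by $t\in\R$, so that $V$ is $\Pi$-graded. Ordinary modules
are placed at $t=0$. The objects of the category $\cM$ are the pairs
$X=(V,\pi)$, with $V$ graded and $\pi\in\End(V)\otimes A$ an invariant
projection of degree $0$. The morphisms $(V,\pi)\to(V',\pi')$ are the
invariants of degree $0$ in $\pi'(\Hom(V,V')\otimes A)\pi$. These spaces are
finite dimensional, so $\cM$ is a semisimple $C^*$-category. We write
\[
\one=(\C,1),\qquad V'\otimes X=(V'\otimes V,1\otimes\pi),\qquad
A_X=\pi(\End(V)\otimes A)\pi.
\]
The functionals $\varphi_V=\Tr(q^{-\hgt}\,\cdot\,)\otimes h$ are faithful,
positive and invariant. By \eqref{KMS} they are tracial on morphisms. Hence
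$\dim_qX:=\varphi_V(\pi)$ is an additive isomorphism invariant, and
\begin{equation}\label{qdim}
\dim_q(V(\lambda)\otimes\one)\leq Zq^{-(2\rho,\lambda)},\qquad
Z:=\sum_{\beta\in Q^+}\mathfrak{p}(\beta)q^{(2\rho,\beta)}<\infty.
\end{equation}

Let $K(\cM)$ be the complexified Grothendieck group, with the simple objects as
orthonormal basis. The character ring $\C[P]^W$ acts on it by
$\chi_\lambda X=V(\lambda)\otimes X$. We regard $f\in\C[P]^W$ as a class
function on $U$. By Frobenius reciprocity its adjoint is $\overline{f}$.

\begin{lem}\label{tempered}
$\|f\xi\|\leq\|f\|_\infty\|\xi\|$ for all $f\in\C[P]^W$ and $\xi\in K(\cM)$.
\end{lem}
\begin{proof}
Let $\|\xi\|=1$ and $\psi(f)=\langle\xi,f\xi\rangle$. For a fixed module $V$
depending on $\xi$, the number $|\psi(\chi_\lambda)|$ is bounded by a constant
times $\dim\Hom_{\Uq}(V,V(\lambda)\otimes V\otimes A)$. By {\bf (a)} it grows
subexponentially.

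The expansion of $(\overline{f}f)^n$ in irreducible characters has $O(n^r)$
terms. Their highest weights have size $O(n)$, and their coefficients are
bounded by $\|f\|_\infty^{2n}$ by the orthogonality relations. For $n=2^k$,
repeated use of the Cauchy-Schwarz inequality gives
\[
\|f\xi\|^2=\psi(\overline{f}f)\leq\psi\bigl((\overline{f}f)^n\bigr)^{1/n}
\leq\|f\|_\infty^2\,e^{o(1)}.\qedhere
\]
\end{proof}

We apply this to the orbit sums $o_\lambda=\sum_{\mu\in W\lambda}e^\mu$, for
which $\|o_\lambda\|_\infty\leq|W|$. For simple $X$ the vector $o_\lambda X$ has
integer coefficients and norm at most $|W|$. So it is a signed sum of at most
$|W|^2$ simple objects, however large $\lambda$ is. This observation takes the
place of the list of graphs of norm two used in \cite{W} and \cite{T1}.

\begin{lem}\label{tight}
There is a constant $C$ such that
$\sum_j(\dim_qY_j)^{1/2}\leq Cq^{-(\rho,\lambda)}$ for every $\lambda\in P^+$
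and every decomposition $V(\lambda)\otimes\one=\bigoplus_jY_j$.
\end{lem}
\begin{proof}
We may assume that the $Y_j$ are simple. Write
$\chi_\lambda=\sum_\mu\dim V(\lambda)_\mu\,o_\mu$, with $\mu\leq\lambda$
dominant. A simple object occurring in $o_\mu\one$ occurs in
$V(\mu')\otimes\one$ for some $\mu'\leq\mu$. By \eqref{qdim} its $q$-dimension
is at most $Zq^{-(2\rho,\mu)}$. Apply to $\chi_\lambda\one$ the linear
functional taking a simple $Y$ to $(\dim_qY)^{1/2}$. This gives
\[
\sum_j(\dim_qY_j)^{1/2}\leq
|W|^2Z^{1/2}\sum_{\beta\in Q^+}\mathfrak{p}(\beta)q^{-(\rho,\lambda-\beta)}.
\qedhere
\]
\end{proof}

\section{The regular representation}
In this section we decompose the representation of $A$ on $L^2(A)$. Limits in
$\lambda$ are taken along $\lambda=n\rho$, $n\to\infty$.

\subsection{The Fock space.}\label{fock}
There are skew derivations $\partial_i^\pm$ of $U^-$ determined by
\[
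\partial_i^\pm(1)=0,\qquad
\partial_i^\pm(E_j^*y)=q^{\pm(\alpha_i,\alpha_j)}E_j^*\partial_i^\pm(y)
+\delta_{ij}c_i\,y,
\]
see \cite[sect. 3]{Kas}. By \eqref{rel}, the inner product
$\langle yv_\lambda,y'v_\lambda\rangle$ ($y,y'\in U^-$) is a polynomial in the
numbers $q^{2(\lambda,\alpha_i)}$. Its limit is the form on $U^-$ for which
$\partial_i^-$ is adjoint to left multiplication by $E_i^*$. This is a version
of the Drinfel'd pairing, which is nondegenerate \cite[8.30]{J}. Being a limit of
positive forms, it is positive definite. Let $\cF$ be the Hilbert space
completion of $U^-$.

For fixed $\beta$ and large $\lambda$, the map
$U^-_\beta\to V(\lambda)_{\lambda-\beta}$, $y\mapsto yv_\lambda$, is bijective
and asymptotically isometric. We identify the two spaces by its unitary part.
Embedding the remaining weight spaces isometrically in the corresponding
$U^-_\beta$, we regard $V(\lambda)$ as a subspace of $\cF$. On each $U^-_\beta$
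the action on $V(\lambda)$ then satisfies
\begin{equation}\label{limit}
K_i\to0,\qquad E_i\to\partial_i^-,\qquad
E_i^*\to\text{left multiplication by }E_i^*.
\end{equation}
On $V(\lambda)\otimes V'$, with $V'$ fixed, the limits of $E_i$ and $E_i^*$
therefore act on the first factor only.

For $X=(V,\pi)$ the algebra $B_\lambda(X)=\End_{\cM}(V(\lambda)\otimes X)$ now
acts on the fixed Hilbert space $\cF\otimes V\otimes L^2(A)$. Let $\cN_{X,0}$ be
the weak closure of the degree zero part $A_{X,0}$ of $A_X$. The next lemma is
a variant of the identification of the quantum flag manifold with a Poisson
boundary in \cite{INT} and \cite{T2}.

\begin{lem}\label{boundary}
{\bf (a)} For $a\in A_{X,0}$ there is a bounded sequence
$T_\lambda\in B_\lambda(X)$ converging $*$-strongly to $1\otimes a$.

{\bf (b)} Every weak limit point of a bounded sequence
$T_\lambda\in B_\lambda(X)$ lies in $1\otimes\cN_{X,0}$.

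{\bf (c)} The projection of $V(\lambda)\otimes V(\mu)$ onto $V(\lambda+\mu)$
converges strongly to the projection onto $\cF\otimes v_\mu$.
\end{lem}
\begin{proof}
{\bf (a)} Let $V'=\Uq\cdot a$. For large $\lambda$ the weight space of weight
$\lambda$ in $V(\lambda)\otimes V'$ is the fixed space
$\bigoplus_\beta U^-_\beta\otimes V'_\beta$, and the joint kernel of the $E_i$
in it has dimension $\dim V'_0$. The joint kernel of the limit operators is
$1\otimes V'_0$, which has the same dimension. Hence there are highest weight
vectors $\xi_\lambda\to1\otimes a$.

Let $T_\lambda:V(\lambda)\to V(\lambda)\otimes V'$ be the intertwiner with
$T_\lambda v_\lambda=\xi_\lambda$. Its norm is $\|\xi_\lambda\|$, and it defines
an element of $B_\lambda(X)$. By \eqref{limit} we have
$T_\lambda(yv_\lambda)\to y\otimes a$ for $y\in U^-$. The components of
$T_\lambda$ in a weight basis of $V'$ are thus uniformly bounded homogeneous
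operators which converge on each $U^-_\beta$. So they converge $*$-strongly.

{\bf (b)} By \eqref{action}, the invariance of $T_\lambda$ gives
\[
[x\otimes1,T_\lambda]=-(K_i\otimes1)(\mathrm{id}\otimes x\cdot)T_\lambda,
\qquad x=E_i,\,E_i^*.
\]
For homogeneous $b\in A_X$ put
$t_\lambda(b)=(\mathrm{id}\otimes\varphi_V(b^*\,\cdot\,))T_\lambda$. These
operators are homogeneous and uniformly bounded, and
$[x,t_\lambda(b)]=-K_i\,t_\lambda(x^*\cdot b)$. By \eqref{limit} any limit of
$t_\lambda(b)$ commutes with the $\partial_i^-$ and with left multiplication on
$U^-$. It is therefore a scalar. The functionals $\varphi_V(b^*\,\cdot\,)$
separate the points of the weak closure of $A_X$, so a limit point of
$T_\lambda$ has the form $1\otimes a$. Compression to $v_\lambda$ shows that
$a\in\cN_{X,0}$.

{\bf (c)} Let $y$ run through a basis of $U^-_\beta$. The vectors
$y(v_\lambda\otimes v_\mu)$ span a weight space of $V(\lambda+\mu)$, and they
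converge to the linearly independent vectors $y\otimes v_\mu$.
\end{proof}

\subsection{Minimal projections.}
Let $\cN_g$ be the $\sigma$-weak closure of $A_g$. Then
$\cN_g\cN_{g'}\subseteq\cN_{g+g'}$, and \eqref{KMS} holds for $a\in\cN_g$ and
$b\in\cN$. In particular $h$ is a trace on $\cN_0$.

\begin{prop}\label{atomic}
The identity is a sum of minimal projections of $\cN_0$.
\end{prop}
\begin{proof}
Let $\varrho$ be the trace class operator on $\cF$ acting on $U^-_\beta$ by
$q^{(2\rho,\beta)}$. The normal functional
$\varphi=\Tr(\varrho\,\cdot\,)\otimes h$ restricts to
$q^{(2\rho,\lambda)}\varphi_{V(\lambda)}$ on $B_\lambda(\one)$. By Lemma
\ref{tight}, mutually orthogonal projections $\pi_j\in B_\lambda(\one)$ satisfy
$\sum_j\varphi(\pi_j)^{1/2}\leq C$.

Let $p_1,\ldots,p_n\in\cN_0$ be mutually orthogonal projections and let
$b=\sum_jjp_j$. By Kaplansky's density theorem and Lemma
\ref{boundary}{\bf (a)}, truncating by functional calculus if necessary,
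$1\otimes b$ is the strong limit of a bounded sequence of self-adjoint elements
of the algebras $B_\lambda(\one)$. Their spectral projections for the intervals
$(j-\frac12,j+\frac12)$ converge strongly to $1\otimes p_j$. Hence
$\sum_j(Zh(p_j))^{1/2}\leq C$.

A nonzero projection dominating no minimal projection could be cut in $n$
pieces of equal trace, for every $n$. This contradicts the last inequality.
\end{proof}

Let $\cP$ be a maximal set of minimal projections of $\cN_0$ such that
$p\cN p'=0$ for distinct $p,p'\in\cP$. For $p\in\cP$ and $X=(V,\pi)$ define the
$\Pi$-graded spaces
\[
H^p=\bigoplus_{g\in\Pi}\cN_g\,p\subseteq L^2(A),\qquad D^p=pH^p,\qquad
H^p_X=\pi(V\otimes H^p).
\]
Then $H^p$ is an $(A,D^p)$-bimodule. Let
$\widetilde{L}_p=\{g\in\Pi\,|\,D^p_g\neq0\}$.

\begin{lem}\label{blocks}
{\bf (a)} Each nonzero $D^p_g$ is spanned by a unitary of $D^p$. The set
$\widetilde{L}_p$ is a subgroup of the kernel of $\hgt$, so it projects
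isomorphically onto a subgroup $L_p\subseteq P$.

{\bf (b)} $\dim H^p_g\leq q^{\hgt(g)}/h(p)$, and $H^p_g=A_g\,p$.

{\bf (c)} The nonzero spaces $H^p_{X,g}$ are irreducible $A_{X,0}$-modules. Two
of them are equivalent if and only if they have the same $p$ and the same class
$g+\widetilde{L}_p$.
\end{lem}
\begin{proof}
{\bf (a)} If $0\neq u\in p\cN_gp$, then $u^*u$ and $uu^*$ lie in
$p\cN_0p=\C p$. So $u$ is a multiple of a unitary and spans $p\cN_gp$. By
\eqref{KMS} we have $\hgt(g)=0$.

{\bf (b)} For $\xi,\eta\in H^p_g$ we have $\eta^*\xi\in\C p$. If
$\xi_j^*\xi_k=\delta_{jk}p$, then the $\xi_j\xi_j^*$ are mutually orthogonal
projections of trace $q^{-\hgt(g)}h(p)$. This gives the bound. The subspace
$A_gp$ is dense in $H^p_g$, hence equal to it.

{\bf (c)} The spaces are finite dimensional, so we may replace $A_{X,0}$ by
$\cN_{X,0}$. This algebra contains $\xi\eta^*$ for $\xi,\eta\in H^p_{X,g}$.
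These elements act on $H^p_{X,g}$ as the rank one operators. They kill
$H^{p'}_{X,g'}$ unless $p\cN_{g'-g}p'\neq0$. In the latter case $p=p'$, and right
multiplication by a unitary of $D^p$ is an equivalence.
\end{proof}

In particular the heights of the degrees occurring in $H^p_X$ are bounded above.

\subsection{Characters.}
Let $\Xi$ be the set of pairs $\omega=(p,g)$ with $p\in\cP$ and
$g\in\Pi/\widetilde{L}_p$. Multiplying the character of $H^p_X$ by the Weyl
denominator gives the integers
\[
N_X(p,g)=\sum_{w\in W}\det(w)\dim H^p_{X,\,g+\rho-w\rho}.
\]
We call $N_X$ the numerator of $X$, and extend it linearly to $K(\cM)$.

\begin{prop}\label{numerator}
$\sum_{\omega\in\Xi}|N_\xi(\omega)|^2\leq|W|^2\|\xi\|^2$ for all
$\xi\in K(\cM)$.
\end{prop}
\begin{proof}
Choose $\kappa\in P^+$ such that all $\mu_w=\kappa+w\rho-\rho$ are dominant.
Weyl's character formula gives
\begin{equation}\label{Weyl}
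\sum_{w\in W}\det(w)\chi_{\lambda+\mu_w}=o_{\lambda+\kappa}.
\end{equation}
Let $X'=\bigoplus_{w,X}V(\mu_w)\otimes X$, with $X$ running through the simple
objects occurring in $\xi$. If $N_\xi(p,g)\neq0$, then $H^p_{X',g+\kappa}\neq0$.
Fix finitely many distinct $\omega=(p,g)$ with this property, choose
representatives $g\in\Pi$, and put
\[
\cW=\bigoplus_{(p,g)}\ \bigoplus_{\beta\in Q^+}
U^-_\beta\otimes H^p_{X',\,g+\kappa+\beta}.
\]
This space is finite dimensional by Lemma \ref{blocks}{\bf (b)}. For large
$\lambda$ it is the sum of the components of degree $g+\kappa+\lambda$ of the
spaces $V(\lambda)\otimes H^p_{X'}$. So both $B_\lambda(X')$ and
$1\otimes\cN_{X',0}$ act on $\cW$. Call their images $C_\lambda$ and $C_\infty$.

By Lemma \ref{boundary}{\bf (a)}, every element of $C_\infty$ is a limit of
elements of $C_\lambda$. A bounded sequence in $C_\lambda$ lifts to a bounded
sequence in $B_\lambda(X')$, so its limit points lie in $C_\infty$ by Lemma
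\ref{boundary}{\bf (b)}. Hence $C_\lambda\to C_\infty$ in the Grassmannian of
$\End(\cW)$. The unital $*$-subalgebras of $\End(\cW)$ form finitely many
unitary conjugacy classes, each of them compact. Along a subsequence we thus
have $C_\lambda=u_\lambda C_\infty u_\lambda^*$ with unitaries $u_\lambda\to1$.

By Lemma \ref{blocks}{\bf (c)}, the spaces
$u_\lambda(1\otimes H^p_{X',g+\kappa})$ are mutually inequivalent irreducible
$B_\lambda(X')$-modules. They are therefore isomorphic to
$\Hom_{\cM}(Y_\omega,V(\lambda)\otimes X')$ for mutually nonisomorphic simple
objects $Y_\omega$, which depend on $\lambda$.

Consider the projection in $B_\lambda(X')$ onto $V(\lambda+\mu_w)\otimes X$. Its
rank in the module attached to $\omega$ is
$\langle Y_\omega,\chi_{\lambda+\mu_w}X\rangle$. By Lemma
\ref{boundary}{\bf (c)}, for large $\lambda$ this equals the rank on
$H^p_{X',g+\kappa}$ of the projection onto $v_{\mu_w}\otimes H^p_X$. That rank is
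$\dim H^p_{X,g+\rho-w\rho}$. By \eqref{Weyl} we conclude that
\[
N_\xi(\omega)=\langle Y_\omega,o_{\lambda+\kappa}\,\xi\rangle
\]
for all chosen $\omega$. Now apply Bessel's inequality and Lemma \ref{tempered}.
\end{proof}

The matrix $(N_X(\omega))$, with $X$ simple, thus has integer entries and norm at
most $|W|$. This implies:

\begin{cor}\label{sparse}
Each row and each column of this matrix has at most $|W|^2$ nonzero entries.
\end{cor}

\section{The highest weight structure}\label{hw}
In this section we fix $p\in\cP$ and omit it from the notation.

\subsection{Implementing the action.}
The following lemma adapts the familiar fact that a closable gradient of a
function vanishes almost everywhere on the zero set of the function,
cf.\ \cite{BH}.

\begin{lem}\label{local}
If a homogeneous element $b\in A$ vanishes on $H_k$ and on $H_{k+\alpha_i}$, then
$E_i\cdot b$ vanishes on $H_k$.
\end{lem}
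\begin{proof}
Assume $\|b\|\leq1$. Write $\delta(a)=E_i\cdot a$ and $K_i\cdot b=\gamma b$. Put
$l=1-bb^*$, $s=1-b^*b$ and $b_n=bs^n$, so that $\|b_n\|\to0$. Let $u\in\cN$ be
the partial isometry in the polar decomposition of $b$. The twisted Leibniz rule
and the identity $bs=lb$ give
\begin{equation}\label{Leibniz}
\begin{split}
\delta(b_n)=\delta(b)s^n&-\sum_{j=0}^{n-1}l^j(1-l)\,\delta(b)\,s^{n-1-j}\\
&-\gamma\sum_{j=0}^{n-1}l^j(1-l)^{1/2}\,u\delta(b^*)u\,(1-s)^{1/2}s^{n-1-j}.
\end{split}
\end{equation}
Since $s$ has degree $0$, left multiplication by $l$ and right multiplication by
$s$ are commuting positive contractions of $L^2(A)$. For $x,y\in[0,1]$ we have
\[
\sum_jx^j(1-x)y^{n-1-j}\leq1,\qquad
\sum_jx^j(1-x)^{1/2}(1-y)^{1/2}y^{n-1-j}\leq1,
\]
the second by the Cauchy-Schwarz inequality. Hence $\delta(b_n)$ is bounded in
$L^2(A)$. Moreover
$\langle a,\delta(b_n)\rangle=\langle E_i^*\cdot a,b_n\rangle\to0$ for $a\in A$.
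So $\delta(b_n)\to0$ weakly.

Let $g$ be the degree of $b$, and let $\xi\in H_k$ and
$\eta\in H_{k+g+\alpha_i}$. The hypothesis gives $b\xi=0$ and $b^*\eta=0$, so
$s\xi=\xi$ and $l\eta=\eta$. By \eqref{Leibniz},
$\langle\eta,\delta(b_n)\xi\rangle=\langle\eta,\delta(b)\xi\rangle$ for all $n$.
By \eqref{KMS}, the functional $a\mapsto\langle\eta,a\xi\rangle$ is a multiple of
$\langle\eta\xi^*,a\rangle$, hence continuous on $L^2(A)$. Therefore
$\langle\eta,\delta(b)\xi\rangle=0$.
\end{proof}

\begin{prop}\label{module}
The pair $(L,D)$ extends to a twisting datum for which $H$ is a unitary module,
with $e_i$ of degree $\alpha_i\in\Pi$. Left multiplication is an embedding
$A\subseteq F(H)$ of module $*$-algebras.
\end{prop}
\begin{proof}
By \eqref{KMS} and Lemma \ref{blocks}{\bf (a)}, the homogeneous unitaries of $D$
act unitarily on $H$. We have $\alpha_i\notin\widetilde{L}$, because
$\hgt(\alpha_i)>0$. By Lemma \ref{blocks}{\bf (c)} there is thus, for each
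$k\in\Pi$, an element $x_k\in A_0$ acting as $1$ on $H_k$ and as $0$ on
$H_{k+\alpha_i}$. Define
\[
e_i\xi=(E_i\cdot x_k)\xi,\qquad\xi\in H_k.
\]
By Lemma \ref{local} this does not depend on the choice of $x_k$. The same $x_k$
serves for all degrees in $k+\widetilde{L}$, so $e_i$ is $D$-linear. It has an
adjoint because the spaces $H_k$ are finite dimensional.

For $a\in A_g$ the element $x_{k+g}a-ax_k$ vanishes on $H_k$ and on
$H_{k+\alpha_i}$. Lemma \ref{local} and the Leibniz rule give
$e_ia-E_i\cdot a-(K_i\cdot a)e_i=0$ on $H_k$. Taking adjoints, we see that the
action on $A$ is given by \eqref{inner}. Consequently \eqref{defect} holds for
all $a\in A$.

Now let $y\neq0$ be any $D$-linear operator of degree $\nu\in P$ such that
$ya=(K_\beta\cdot a)y$ for all $a\in A$. Then $y'=K_\beta^{-1}y$ commutes with
$A$. Put $d=y'(p)\in H_\nu$. Some element of $A_0$ acts as $p$ on $H_0$ and on
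$H_\nu$, so $d=pd\in D$. Since $H=Ap$, the operator $y'$ is right multiplication
by $d$. In particular $d\neq0$ and $\nu\in L$. For a unitary $u\in D$ of weight
$\mu$, the $D$-linearity of $y$ gives $du=q^{(\beta,\mu)}ud$. Comparing norms, we
find that $\beta\perp L$ and that $d$ is central.

For a Serre polynomial $y=s(e)$ we have $\nu=\beta\neq0$, which cannot both lie
in $L$ and be orthogonal to $L$. Hence $s(e)=0$. If $y_{ij}\neq0$, then
$\alpha_i-\alpha_j\in L$ and $\alpha_i+\alpha_j\perp L$. So $\alpha_j$ is the
image of $\alpha_i$ under the orthogonal involution with $(-1)$-eigenspace
$\R L$. Thus $j$ is determined by $i$, and $c_i=c_j$, and $y_{ji}=y_{ij}^*$. Let
$S$ be the set of $i$ for which such a $j$ exists, put $\tau i=j$, and let $d_i$
be the element $d$ attached to $y_{i,\tau i}$. This is a twisting datum, and
\eqref{twrel} holds.

Finally, the kernel of $A\to F(H)$ is a proper invariant ideal. If it contains
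$a$, then it contains the invariant component $h(a^*a)1$ of $a^*a$. So the kernel
is zero.
\end{proof}

Each $H_X$ is now a $\Pi$-graded unitary module, and the morphisms of $\cM$ act
as module maps. The space $H_{X,g}$ is the orthogonal sum of
$\sum_ie_i^*H_{X,g+\alpha_i}$ and the joint kernel of the $e_i$. Since the heights
are bounded above, $H_X$ is an orthogonal sum of graded highest weight modules.
Each summand has a highest degree in $\Pi/\widetilde{L}$, and each highest degree
occurs finitely often.

\subsection{The Casimir operator.}
For $g=(\mu,t)$ let $\overline{g}=\overline{\mu}$ be the orthogonal projection of
$\mu$ on $L^\perp$. For $j\in S$ we have
$\overline{\alpha}_j=(\alpha_j+\alpha_{\tau j})/2$. These vectors are linearly
independent when $j$ runs through representatives of the $\tau$-orbits. We can
therefore choose $\zeta\in L^\perp$ such that the positive scalars $d_jd_j^*$
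($j\in S$) are equal to
$q^{4(\overline{\alpha}_j,\zeta)-2|\overline{\alpha}_j|^2}$. Put
$\Upsilon(g)=2|\overline{g}+\zeta|^2$. Then
\begin{equation}\label{zz}
z_jz_{\tau j}=q^{\Upsilon(g)-\Upsilon(g-\alpha_j)}\quad
\text{on vectors of degree }g,\qquad j\in S.
\end{equation}

Call $g,g'\in\Pi/\widetilde{L}$ linked if $g-g'\in\mathbb{Z}S+\widetilde{L}$ and
$\Upsilon(g)=\Upsilon(g')$. The kernel of $\beta\mapsto\overline{\beta}$ on
$\mathbb{Z}S$ is generated by the elements
$\alpha_j-\alpha_{\tau j}\in\widetilde{L}$. A linkage class thus embeds in the
intersection of a sphere with a translated lattice. Hence linkage classes are
finite.

The next proof follows Kac's derivation of the character formula
\cite[Ch. 9, 10]{Kac}. The numerator of a graded module is defined by the same
formula as $N_X$.

\begin{lem}\label{linkage}
The numerator of a graded highest weight module of highest degree $g$ equals $1$
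at $g$. Every other point of its support is linked to $g$ and has smaller height.
\end{lem}
\begin{proof}
We consider graded modules without inner product, with operators $f_j$ in place
of the $e_j^*$. Both families are required to satisfy the Serre relations. For a
word $x=e_{i_1}\cdots e_{i_n}$ of weight $\beta$, the relation \eqref{twrel} gives
\begin{equation}\label{straighten}
xf_j=q^{-(\beta,\alpha_j)}f_jx+r_j^-(x)-r^+_{\tau j}(x)z_{\tau j},
\end{equation}
where
\[
r_j^\pm(x)=c_j\sum_{k:\,i_k=j}
q^{\pm(\alpha_j,\alpha_{i_{k+1}}+\cdots+\alpha_{i_n})}
e_{i_1}\cdots e_{i_{k-1}}e_{i_{k+1}}\cdots e_{i_n}.
\]
The $r_j^\pm$ do not depend on the datum. They annihilate the Serre polynomials
\cite[1.4]{L}, and are defined on $U^+$.

The Verma module is $M(g)=U^-\otimes D$, with $1\otimes1$ in degree $g$. Here
$f_j$ is left multiplication by $E_j^*$, and
$e_i=\partial_i^--z_i\partial^+_{\tau i}$. The relation \eqref{twrel} is
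immediate. By \eqref{straighten} a Serre polynomial in the $e_i$ commutes with
each $f_j$ up to a scalar. It kills $1\otimes D$, so it vanishes. The numerator of
$M(g)$ is the delta function at $g$, and $M(g)$ has a unique irreducible graded
quotient $L(g)$. A unitary highest weight module is irreducible, since the joint
kernel of the $e_i$ is the $D$-span of its generator. So it equals $L(g)$.

The quantum Casimir operator \cite[6.1]{L} is a series $\Omega=\sum_ay_ax_a$ with
$y_a\in U^-_{\beta_a}$ and $x_a\in U^+_{\beta_a}$. It has constant term $1$ and
finitely many terms for each value of $\beta_a$, and it satisfies
$\Omega E_j^*=E_j^*\Omega K_j^2$. Formula \eqref{straighten} holds in $\Uq$ with
$\tau=\mathrm{id}$ and $z_j=K_j^2$. Comparing the coefficients of $1$ and of
$K_j^2$ in the triangular decomposition, we obtain
\[
\begin{split}
\sum_aq^{-(\beta_a,\alpha_j)}y_aE_j^*\otimes x_a+\sum_ay_a\otimes r_j^-(x_a)&=0,\\
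\sum_aE_j^*y_a\otimes x_a+\sum_ay_a\otimes r_j^+(x_a)&=0.
\end{split}
\]
Let the same series act on $M(g)$. We use \eqref{straighten}, the first identity
for $j$ and the second for $\tau j$. This gives
$\Omega f_j=f_{\tau j}\Omega z_{\tau j}$, whence
$\Omega^2f_j=f_j\Omega^2z_jz_{\tau j}$. By \eqref{zz}, $\Omega^2$ acts on
$U^-_\beta\otimes D$ by $q^{\Upsilon(g)-\Upsilon(g-\beta)}$ if
$\beta\in\mathbb{Z}S$, and by $0$ otherwise.

Every nonzero graded subquotient of $M(g)$ contains a nonzero homogeneous vector
killed by all $e_i$. Such a vector is fixed by $\Omega$, so its degree is linked
to $g$. The linkage class is finite, so $M(g)$ has a finite composition series.
Its factors are $L(g)$, once, and modules $L(g')$ with $g'$ linked to $g$ and of
smaller height. Inverting this unitriangular relation between the characters
proves the lemma.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}.}
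Suppose that $H_X$ has a summand whose highest degree lies in a given linkage
class. Among these highest degrees choose one, say $g$, of maximal height. Lemma
\ref{linkage} shows that $N_X(p,g)>0$. Linkage classes are finite, so Corollary
\ref{sparse} has two consequences:
\begin{enumerate}
\item[{\bf --}] the module $H=H_{\one}$ has finite length;
\item[{\bf --}] up to isomorphism, only finitely many simple $X\in\cM$ admit a
nonzero degree preserving module map $H\to H_X$.
\end{enumerate}
For each such $X=(V_X,\pi_X)$ the degree preserving module maps
$H\to H_X\subseteq V_X\otimes H$ form a finite dimensional space. Their components
span a finite dimensional subspace $F_0\subseteq F(H)$.

Since $H$ is finitely generated, any module map $H\to V\otimes H$ is a finite sum
of $\Pi$-homogeneous ones. So $F(H)$ is spanned by the components of degree
preserving module maps $T:H\to V\otimes H$ with $V$ graded. Decompose
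$V\otimes\one$ in simple objects by isometries $u_j:X_j\to V\otimes\one$, with the
$X_j$ taken from fixed representatives. Then $T=\sum_ju_j(u_j^*T)$. The components
of $u_j$ lie in $A$, and those of $u_j^*T$ lie in $F_0$. Hence $F(H)=AF_0$, and
$F(H)=F_0^*A$ by taking adjoints. With Proposition \ref{module} this proves
{\bf (d)}.

For $s>0$ and $a\in A$ with degree zero component $a_0$, put
\[
\theta_s(a)=\sum_{k\in\Pi/\widetilde{L}}q^{-s\hgt(k)}\Tr(a_0|_{H_k}).
\]
The sum converges, because $H$ has finite length and $\mathfrak{p}$ grows
polynomially. The functional $\theta_s$ is positive, and
$|\theta_s(a)|\leq\|a_0\|\theta_s(1)$. It satisfies
$\theta_s(ab)=q^{-s\hgt(g)}\theta_s(ba)$ for $a\in A_g$. Any limit point of
$\theta_s/\theta_s(1)$ as $s\to0$ is therefore a tracial state. This proves
{\bf (c)} and completes the proof of Theorem \ref{main}. \qed

\section{The von Neumann algebra}
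In this section we record what the proof gives for the weak closure $\cN$. For
$D$ as in a twisting datum, let $W^*(D)$ be its weak closure with respect to the
canonical trace. This is the von Neumann algebra of a possibly noncommutative
torus of dimension at most $r$.

\begin{thm}\label{vN}
If $A$ satisfies the conditions of Theorem \ref{main}, then
\[
\cN\simeq\bigoplus_{p\in\cP}\mathcal{L}(l_2(I_p))\,\overline{\otimes}\,W^*(D^p),
\qquad |\cP|\leq|W|^2,
\]
where $I_p$ indexes a homogeneous orthogonal $D^p$-basis of $H^p$. In particular
$\cN$ is semifinite and injective.
\end{thm}
\begin{proof}
By Proposition \ref{atomic} the identity is a sum of minimal projections of
$\cN_0$. By the maximality of $\cP$, each of them is equivalent to exactly one
$p\in\cP$ through a homogeneous partial isometry. The partial isometries attached
to a given $p$ form an orthogonal $D^p$-basis of $H^p$, and $p\cN p=W^*(D^p)$.
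This gives the decomposition. For every $p$ we saw that $N_{\one}(p,g)\neq0$ for
some $g$. So Corollary \ref{sparse} bounds $|\cP|$.
\end{proof}

Our last statement needs no growth assumption. For the classical group
$\mathrm{SU}(2)$, the absence of ergodic actions on $\mathrm{II}_1$ factors is
Wassermann's theorem \cite{W}.

\begin{cor}
Let $A$ be any quantum homogeneous space. If $\cN$ has a nonzero finite direct
summand, then $A\simeq\End(V(\lambda))$ for some $\lambda\in P^+$. In particular
the $q$-deformation of $U$ has no ergodic action on a $\mathrm{II}_1$ factor.
\end{cor}
\begin{proof}
The finite summand provides a tracial state on $A$, so Theorem \ref{vN} applies
and some $I_p$ is finite. The heights in $H=H^p$ are then bounded below, so no
$e_i^*$ is injective. By \eqref{twrel} we have $e_ie_i^*\geq c_i$, unless
$\tau i=i$ and $d_i>0$. Hence $S=\Sigma$ and $\tau=\mathrm{id}$, which forces $L=0$.

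So $H$ is finite dimensional, and the operators $e_i$ and $d_i^{1/2}K_i$ define a
$*$-representation of $\Uq$ on it. The elements $\xi\eta^*\in\cN$
($\xi,\eta\in H$) act as the rank one operators, so $A=\End(H)$ by density. The
invariants of $A$ are the scalars, hence $H$ is irreducible.
\end{proof}

\end{document}
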